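\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Isospectral domains with arbitrary boundaries:\\ length, holes and curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Dirichlet spectrum of a finitely connected planar domain determines the length
of its boundary, finite or infinite, with no regularity assumed. If such a domain is isospectral
to a smooth one, then it has at least as many holes, and in the case of equality its boundary has
square integrable curvature. The proof turns the Kac--McKean--Singer heat expansion into an
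inequality whose defect measures the roughness of the boundary.
\end{abstract}

\section{Introduction}\label{sec:intro}

Kac \cite{K} asked whether a planar domain is determined by the eigenvalues $\lambda_j$ of its
Dirichlet Laplacian. It is not \cite{GWW}, but a good deal can be heard. If $\Omega$ is smooth, with
area $A$, boundary length $L$, curvature $\kappa$ and $h$ holes, then \cite{MS,Sm}
\begin{equation}\label{eq:heat}
Z(t):=\sum_j e^{-\lambda_jt}=\frac{A}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac{1-h}{6}
+\frac{\sqrt t}{256\sqrt\pi}\int_{\partial\Omega}\kappa^2\dd s+O(t).
\end{equation}
This formula can only compare two domains which are both known to be smooth. The same restriction
is present in the compactness theorem of \cite{OPS} and in the spectral determination of nearly
circular ellipses \cite{HZ}; see \cite{Kr} for a recent survey. It is not harmless. Levitin,
Parnovski and Polterovich \cite{LPP} showed that under mixed Dirichlet--Neumann conditions a simply
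connected domain can be isospectral to a domain with a hole, and a smooth domain to a non-smooth
one. It is natural to ask whether either can happen in Kac's original problem.

Earlier answers assume some regularity of the competing domain. The first two terms of
\eqref{eq:heat} hold for Lipschitz domains \cite{Br}, see also \cite{FL}, and the third term is
known for polygons \cite{BS}. Lu and Rowlett \cite{LR} and Nursultanov, Rowlett and Sher \cite{NRS}
showed that corners can be heard among \emph{piecewise smooth} domains, under a restriction on the
topology. In a different setting, Smith and Zworski \cite{SZ} read the Sobolev regularity of a
bounded potential from its heat trace.

Here we assume nothing about the boundary. Let $\Omega\subset\mathbb R^2=\mathbb C$ be a connected
open set. We call it \emph{finitely connected, with $h$ holes}, if its complement in the Riemann
sphere has $h+1$ components, none of which is a point. (Punctures do not affect the spectrum and
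can be filled in.) By Koebe's theorem there is a conformal map $f:G\to\Omega$, where $G$ is a
bounded domain whose boundary consists of $h+1$ disjoint circles. Put
\[
\Omega_\varepsilon=f(\{z\in G:\dist(z,\partial G)>\varepsilon\}),\qquad
L=\lim_{\varepsilon\to0}\mathrm{Length}(\partial\Omega_\varepsilon)\in(0,\infty].
\]
The limit exists because the means of $|f'|$ over concentric circles are convex in the logarithm of
the radius. If $L<\infty$, then $f'$ is in the Hardy class near each circle \cite[Chapters 2, 3]{Du}.
Hence $f$ is continuous on $\overline G$, and $f'$ has nontangential limits almost everywhere, which
are also attained in $L^1$. The boundary is then traced by $h+1$ closed rectifiable curves of total
length $L$; a slit is traced twice. We denote by $\gamma$ their parametrization by arc length, with
$\Omega$ on the left. If these curves are simple and disjoint, we say that $\Omega$ has \emph{Jordan
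boundary}. We set
\[
\mathcal E=\int|\gamma''|^2\dd s\quad(\mathcal E=\infty\text{ if }\gamma\notin H^2),\qquad
R(t)=Z(t)-\frac{A}{4\pi t}+\frac{L}{8\sqrt{\pi t}}-\frac{1-h}{6}.
\]

Our main result, Theorem~\ref{thm:main}, says that $A$ and $L$ are spectral invariants of all
finitely connected domains, and that \emph{a finitely connected domain isospectral to a smooth one
either has more holes, or has the same number of holes and $\mathcal E<\infty$}. In particular, a
simply connected domain is never isospectral to a smooth domain with holes, and if it is isospectral
to a smooth domain at all, then $\gamma\in C^{1,1/2}$. The reason is that $R(t)$ is nonnegative up to
an exponentially small error, and bounds from above the failure of the boundary to be straight at
the scale $\sqrt t$. We also show that for every rectifiable Jordan boundary
$R(t)/\sqrt t\to\mathcal E/(256\sqrt\pi)$, whether $\mathcal E$ is finite or not. We do not settle
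Kac's question for smooth domains; what is left open is described in section~\ref{sec:open}.

The proofs combine Brownian loops with integral geometry. The use of Brownian motion for the heat
expansion goes back to Kac and to Louchard \cite{Lo}. For convex domains, the relation between the
heat coefficients and the convex hull of the loop is due to Goldman \cite{Go}. Our measure of
roughness, the excess of arcs over chords, is a version of one used by Bishop \cite{Bi}. The new
point is that the kinematic formula produces a remainder of one sign for arbitrary domains, and that
this remainder controls the roughness.

\section{Basic example}\label{sec:basex}

Let $\dd g=\dd x\dd\varphi/2\pi$ be the invariant measure on orientation preserving motions of the
plane. Let $\dd\ell$ be the invariant measure on unoriented lines, normalized as in Crofton's
formula $\int\#(\ell\cap\alpha)\dd\ell=2\,\mathrm{Length}(\alpha)$, see \cite{Sa}.

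Throw a needle $I$ of length $r$ on a smooth domain $\Omega$. If a line $\ell$ cuts $\Omega$ in
chords of lengths $c_i$, then $\int\sum c_i\dd\ell=\pi A$ and $\int\sum1\dd\ell=L$. Therefore
\[
\int\one[gI\subset\Omega]\dd g=\frac1\pi\int\sum_i(c_i-r)_+\dd\ell
=A-\frac{Lr}{\pi}+\frac1\pi\int\sum_i(r-c_i)_+\dd\ell .
\]
The last term is nonnegative and counts short chords. It detects places where the boundary bends
sharply inwards, but it does not detect a re-entrant corner.

The heat trace is obtained by throwing a Brownian loop instead of a needle. The convex hull of the
loop has straight edges, which act as needles. Behind each edge there is a pocket which the loop
does not visit, and the pockets detect the re-entrant parts. For a polygon with angles $\beta_i$,
the formula of \cite{BS} reads
\[
R(t)=\sum_i\frac{(\pi-\beta_i)^2}{24\pi\beta_i}+O(e^{-c/t}),
\]
and corners of both kinds do contribute with the same sign.

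\section{Main construction}\label{sec:main}

From now on $r=\sqrt t$ and $t$ is small. Let $S$ be the range of the Brownian bridge from $0$ to $0$
of duration one, with generator $\Delta$. Let $K$ be its convex hull, with perimeter $P$, area $|K|$
and diameter $D$. Almost surely $K$ has interior points. The bridge reaches a given line at distance
$b$ from the origin with probability $e^{-b^2}$. So $D$ has Gaussian tails, and Cauchy's formula
gives $\E P=\pi^{3/2}$. By \cite{Go}, $\E|K|=2\pi/3$ in this normalization. We write $S_r=rS$ and
$K_r=rK$.

For any open set, the Feynman--Kac formula \cite{Si} and the rotational invariance of the bridge give
\begin{equation}\label{eq:FK}
4\pi t\,Z(t)=\int_\Omega\PP(x+S_r\subset\Omega)\dd x=\E\int\one[gS_r\subset\Omega]\dd g .
\end{equation}
The probability is at most one and tends to one for each $x\in\Omega$. Hence $4\pi tZ(t)\to A$,
whether $A$ is finite or not.

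Suppose now that $\Omega$ has Jordan boundary of class $C^1$. A motion $g$, together with a point
$p\in\partial\Omega\cap g\,\partial K_r$, is specified by three parameters: the arc length
coordinates $s$ and $\tau$ of $p$ on the two curves, and the angle $\varphi\in(-\pi,\pi]$ from the
tangent of $\partial\Omega$ to that of $g\,\partial K_r$, which is oriented counterclockwise. The
area formula yields Poincar\'e's formula \cite{Sa}: for any function $a\ge0$ of the pair $(g,p)$,
\begin{equation}\label{eq:poincare}
\int\sum_{p}a(g,p)\dd g=\frac1{2\pi}\iiint a\,|\sin\varphi|\dd s\dd\tau\dd\varphi .
\end{equation}
It also shows that for almost every $g$ the two curves meet at finitely many points, at each of
which both are differentiable and cross transversally. We consider only such $g$. Then
$gK_r\setminus\Omega$ is a compact surface with boundary, and we put
\[
\Phi(g)=\chi(gK_r\setminus\Omega)-\one[gS_r\not\subset\Omega],
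\]
where $\chi$ is the Euler characteristic.

\begin{thm}\label{thm:identity}
If $\Omega$ has Jordan boundary of class $C^1$, then
\begin{equation}\label{eq:identity}
4\pi t\,R(t)=\E\int\Phi(g)\dd g .
\end{equation}
For each $d>0$, the event $rD\ge d$ contributes $O(e^{-c/t})$ to this expectation, with constants
depending only on $d$ and on upper bounds for $A$, $L$, $h$. If $rD<\diam\Omega$, then
$\chi(gK_r\setminus\Omega)$ is the number $N$ of components of $gK_r\setminus\Omega$, and $\Phi\ge0$.
\end{thm}

\begin{proof}
The principal kinematic formula \cite{Fe} states that for planar bodies $X$, $Y$, each of which is
smooth or convex,
\[
\int\chi(X\cap gY)\dd g=|X|\chi(Y)+\chi(X)|Y|+\frac{1}{2\pi}
\mathrm{Length}(\partial X)\,\mathrm{Length}(\partial Y).
\]
Let $\Omega$ be smooth, and let $B$ be a large closed disk. We take $Y=K_r$, apply the formula to
$X=B$ and to $X=B\setminus\Omega$, and subtract. Since $\chi(B\setminus\Omega)=h$, we get
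\begin{equation}\label{eq:kin}
\int\bigl(1-\chi(gK_r\setminus\Omega)\bigr)\dd g=A-\frac{LPr}{2\pi}+(1-h)|K|r^2 .
\end{equation}
A $C^1$ boundary can be approximated in $C^1$ by smooth ones. For almost every $g$, the integrand
and the number $n(g)$ of crossings are eventually constant along the approximation. The integrand
vanishes outside a fixed compact set of motions and is bounded by $n(g)+h+2$, while $\int n\dd g$
converges by \eqref{eq:poincare}. So \eqref{eq:kin} passes to the limit by the generalized dominated
convergence theorem.

Now $\one[gS_r\subset\Omega]=1-\chi(gK_r\setminus\Omega)+\Phi(g)$. We integrate, take the
expectation and use \eqref{eq:FK} and the values of $\E P$ and $\E|K|$ to obtain \eqref{eq:identity}.
The same identity shows that $|\int\Phi\dd g|\le C(1+D^2)$, which proves the second claim.

A bounded component of the complement of $gK_r\setminus\Omega$ lies in $gK_r$ and is a component of
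$\Omega$. As $\Omega$ is connected, there is none if $rD<\diam\Omega$. Then all components of
$gK_r\setminus\Omega$ are disks, so $\chi=N$. Finally, $N\ge1$ whenever $gS_r\not\subset\Omega$.
\end{proof}

\section{The remainder and short arcs of the boundary}\label{sec:lower}

For a domain with $L<\infty$, we measure the roughness at the scale $r$ by
\[
W(r)=\int\bigl(r-|\gamma(s+r)-\gamma(s)|\bigr)\dd s ,
\]
where the integral is taken over all the boundary curves.

\begin{thm}\label{thm:lower}
There is an absolute constant $c_0>0$ such that, for every finitely connected domain with $L<\infty$,
\begin{equation}\label{eq:lower}
R(t)\ge c_0\,\frac{W(\sqrt t)}{t}-O(e^{-c/t}).
\end{equation}
Consequently:
\begin{itemize}
\item $\liminf_{t\to0}R(t)\ge0$;
\item if $\mathcal E=\infty$, then $R(t)/\sqrt t\to\infty$;
\item if $1<\sigma<2$ and $\int_0^1R(t)\,t^{1/2-\sigma}\dd t<\infty$, then $\gamma\in H^\sigma$.
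\end{itemize}
\end{thm}

\begin{proof}
We first take $\Omega$ smooth. Let $r$ be less than the length of each boundary curve and less than
$\diam\Omega/100$.

\emph{Short arcs.} For a line $\ell$ transversal to $\partial\Omega$, call a component of
$\partial\Omega\setminus\ell$ a \emph{short arc} if its length is at most $r$. Let $m(\ell)$ be the
number of short arcs. If $\ell$ meets $\gamma[s,s+r]$ in $n$ points, then $\gamma[s,s+r]$ contains
$(n-1)_+$ short arcs. Moreover, for almost every $\ell$, the number $n$ is odd exactly when $\ell$
meets the segment from $\gamma(s)$ to $\gamma(s+r)$. By Crofton's formula,
\[
2\bigl(r-|\gamma(s+r)-\gamma(s)|\bigr)=\int\bigl(n-\one[n\text{ odd}]\bigr)\dd\ell
\le2\int(n-1)_+\dd\ell .
\]
A given short arc lies in $\gamma[s,s+r]$ for a set of $s$ of measure at most $r$. Hence
\begin{equation}\label{eq:crofton}
W(r)\le r\int m(\ell)\dd\ell .
\end{equation}
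A short arc and the segment joining its ends bound a region, which we call its \emph{cap}. The arc
is \emph{inner} if the points of the cap next to the arc belong to $\Omega$, and \emph{outer}
otherwise.

\emph{Loops with a pocket.} Let $U$ be the union of the left, bottom and right sides of the square
$[-20,20]\times[0,40]$. By the support theorem for the Brownian bridge, the Hausdorff distance from
$S$ to $U$ is at most one with some probability $p_0>0$. Fix such a loop. Then $D\le60$ and
$K\supset[-19,19]\times[1,39]$. Let $z$ be the highest point of $K$ on the vertical axis. The disk
$B(z,18)$ misses $S$, so it contains no extreme point of $K$. Thus $z$ lies on an edge of $K$ which
crosses this disk, and the slope of the edge is at most $2/19$ in absolute value. By convexity,
$K\cap B(z,4)$ is a half-disk.

For a motion $g$, let $\ell$ be the line containing the corresponding edge of $gK_r$, and let $z_g$
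be the image of $z$. Among the short arcs of $\ell$ which lie in $B(z_g,3r)$, let $m_1(g)$ count the
inner arcs on the side of $\ell$ opposite to $gK_r$, and let $m_2(g)$ count the outer arcs on the
same side as $gK_r$. We claim that
\begin{equation}\label{eq:claim}
\Phi(g)\ge\max\{m_1(g),m_2(g)\}.
\end{equation}

Consider an arc counted by $m_2$. Its cap lies in the half-disk, and the points just outside the cap
along the arc belong to $\Omega$. So the component of $gK_r\setminus\Omega$ containing the arc lies
in the closed cap, and therefore misses $gS_r$. Two different arcs cannot each lie in the cap of the
other, so they give different components. If $gS_r\not\subset\Omega$, there is a further component
which meets $gS_r$. Hence $\Phi\ge m_2$.

The arcs counted by $m_1$ have their ends in $gK_r\setminus\Omega$. Form a graph whose vertices are
the $N$ components of this set and whose edges are these arcs. Suppose that the graph has a cycle,
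possibly of length one. Then there is a Jordan curve $J$, disjoint from $\Omega$, which consists of
some of these arcs and of paths in $gK_r$. The caps of these arcs are nested or disjoint; choose an
arc of $J$ with a maximal cap. The points just outside this cap can be joined to infinity, avoiding
$J$, within the open half-plane opposite to $gK_r$. So the points just inside it, which belong to
$\Omega$, are enclosed by $J$. Then all of $\Omega$ is enclosed by $J$, which is impossible because
$\diam J\le62r$. The graph is therefore a forest. If $m_1\ge1$, this gives $N\ge m_1+1$ and
$\Phi\ge m_1$. This proves \eqref{eq:claim}.

A motion is specified by the line $\ell$, the side on which $gK_r$ lies, and the position $u$ of
$z_g$ along $\ell$. In these coordinates $\dd g=\dd\ell\dd u/2\pi$. Each short arc is counted by
$m_1+m_2$ for one choice of the side and for an interval of $u$ of length at least $2r$. By
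\eqref{eq:claim} and \eqref{eq:crofton},
\[
\int\Phi\dd g\ge\frac12\int(m_1+m_2)\dd g\ge\frac r{2\pi}\int m(\ell)\dd\ell\ge\frac{W(r)}{2\pi}.
\]
For all other loops with $rD<\diam\Omega$ we have $\Phi\ge0$. So Theorem~\ref{thm:identity} gives
\eqref{eq:lower} with $c_0=p_0/8\pi^2$.

\emph{General domains.} We apply this to $\Omega_\varepsilon$. The error term and the admissible
range of $t$ are uniform in small $\varepsilon$. For fixed $t$, the heat traces converge to $Z(t)$ by
\eqref{eq:FK} and monotone convergence. The areas and the lengths converge too. Since $f$ is
continuous on $\overline G$ and the boundary values of $f'$ are attained in $L^1$, the arc length
parametrizations converge locally uniformly, and so $W(r)$ converges. This proves \eqref{eq:lower}.

Finally, on a boundary curve of length $l$ write $\gamma'=\sum a_\xi e^{i\xi s}$, where
$\xi\in(2\pi/l)\mathbb Z\setminus\{0\}$ and $\sum|a_\xi|^2=1$. By Parseval's identity,
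\begin{equation}\label{eq:fourier}
\begin{split}
W(r)&\ge\frac1{2r}\int\bigl(r^2-|\gamma(s+r)-\gamma(s)|^2\bigr)\dd s
=\frac{lr}{2}\sum|a_\xi|^2\Bigl(1-\frac{\sin^2(\xi r/2)}{(\xi r/2)^2}\Bigr)\\
&\ge c\,lr\sum|a_\xi|^2\min\{1,\xi^2r^2\}.
\end{split}
\end{equation}
Thus $W(r)/r^3\to\infty$ if $\gamma\notin H^2$. Also, convergence of $\int_0^1W(r)r^{-2\sigma}\dd r$
implies that $\sum|a_\xi|^2|\xi|^{2\sigma-2}<\infty$. The three consequences follow.
\end{proof}

\section{The length of an arbitrary boundary}\label{sec:length}

The remainder $R(t)$ is of use only if the spectrum determines $L$. We now show that it does.

\begin{thm}\label{thm:length}
For every finitely connected domain of finite area,
\[
\lim_{t\to0}\,8\sqrt{\pi t}\,\Bigl(\frac{A}{4\pi t}-Z(t)\Bigr)=L\in(0,\infty].
\]
\end{thm}

\begin{proof}
Put $q_r(x)=\PP(x+S_r\not\subset\Omega)$. By \eqref{eq:FK}, the claim is that
$r^{-1}\int_\Omega q_r\to\sqrt\pi L/2$. The upper bound follows from Theorem~\ref{thm:lower} if
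$L<\infty$, and is trivial otherwise. For the lower bound we may assume that
$\int_\Omega q_{r_j}\le Cr_j$ for some sequence $r_j\to0$.

We first show that $L<\infty$, by an argument in the manner of Keldysh and Lavrentiev (compare
\cite[Chapter 10]{Du}). Let $d(x)=\dist(x,\partial\Omega)$. With positive probability, $S$ separates
the circles of radii $2$ and $3$ about the origin. The diameters of the components of the complement
of $\Omega$ are bounded from below. Hence $q_r(x)\ge c$ if $d(x)\le2r$ and $r$ is small, and the set
$\{x\in\Omega:d(x)\le2r_j\}$ has area $O(r_j)$. Since $A<\infty$, the functions
\[
\eta_j=\min\{1,(d/r_j-1)_+\}\circ f
\]
have compact support in $G$. They are eventually equal to one on every compact subset of $G$, and
$\int_G|\nabla\eta_j||f'|\le C$.

Fix a boundary circle of $G$. After a M\"obius map which preserves concentric circles, we may assume
that it is the unit circle and that $G$ lies inside it. Let $\psi$ be a fixed smooth cut-off which
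equals one near this circle and vanishes outside a collar of it. The function $v=\psi\eta_jf'$ is
Lipschitz with compact support in the unit disk. By the Cauchy--Pompeiu formula, to whose kernel we
may add a holomorphic function,
\[
v(z)=-\frac1\pi\int k(\zeta,z)\,\bar\partial v(\zeta)\dd^2\zeta,\qquad
k=\frac1{\zeta-z}+\frac{\bar z}{1-\bar z\zeta}=\frac{1-|z|^2}{(\zeta-z)(1-\bar z\zeta)} .
\]
Let $|z|=\rho$ be close to one, and let $j\to\infty$. For large $j$ we have $v(z)=f'(z)$ and
$\bar\partial v=f'\bar\partial\psi+\psi f'\bar\partial\eta_j$. The first term gives a contribution
which is bounded uniformly in $\rho$. The second is bounded in $L^1$, and its support tends to the
unit circle, where $|k|$ is the Poisson kernel. Therefore $\int_{|z|=\rho}|f'||\mathrm dz|\le C'$,
with $C'$ independent of $\rho$. So $L<\infty$.

Now let $\zeta\in\partial G$ be a point at which $f'$ has a nontangential limit $a\ne0$. Let $\nu$ be
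the inward unit normal at $\zeta$, fix $u>0$, and put $x_r=f(\zeta+ru\nu)$. The maps
$w\mapsto(f(\zeta+rw)-x_r)/r$ converge to $a(w-u\nu)$, locally uniformly on the half-plane
$\operatorname{Re}(w\bar\nu)>0$. The image of this half-plane is bounded by a line $\ell$ at distance
$|a|u$ from the origin. Koebe's quarter theorem, applied to $f^{-1}$, gives
$d(f(z))\le4|f'(z)|\dist(z,\partial G)$. Hence every point of $\ell$ is a limit of points of
$(\partial\Omega-x_r)/r$ as $r\to0$.

Suppose that the bridge hits $\ell$. Then almost surely $S$ contains a closed curve which surrounds
the first hitting point. This follows from the strong Markov property, because planar Brownian
motion immediately makes closed loops around its starting point, and the bridge is absolutely
continuous with respect to it before time one. For small $r$ this curve surrounds a point of
$(\partial\Omega-x_r)/r$. That point lies in a component of the rescaled complement of diameter at
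least $c/r$, which must meet the curve. By Fatou's lemma,
$\liminf q_r(x_r)\ge e^{-|a|^2u^2}$.

We change variables by $x=f(\zeta+ru\nu)$ and use Fatou's lemma again:
\[
\liminf_{r\to0}\frac1r\int_\Omega q_r
\ge\int_{\partial G}\int_0^\infty|f'(\zeta)|^2e^{-|f'(\zeta)|^2u^2}\dd u\,|\mathrm d\zeta|
=\frac{\sqrt\pi}2L .\qedhere
\]
\end{proof}

\section{The remainder for Jordan boundaries}\label{sec:upper}

For Jordan boundaries, the last two statements of Theorem~\ref{thm:lower} can be reversed.

\begin{thm}\label{thm:upper}
Let $\Omega$ be a finitely connected domain with Jordan boundary of finite length. Then
\begin{equation}\label{eq:limit}
\lim_{t\to0}\frac{R(t)}{\sqrt t}=\frac{\mathcal E}{256\sqrt\pi}\in(0,\infty].
\end{equation}
If $3/2<\sigma<2$, then $\gamma\in H^\sigma$ if and only if
$\int_0^1R(t)\,t^{1/2-\sigma}\dd t<\infty$, and in this case $R(t)\to0$.
\end{thm}

\begin{proof}
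In view of Theorem~\ref{thm:lower}, we may assume that $\gamma\in H^\sigma$ with $3/2<\sigma\le2$.
Then $\gamma\in C^1$, and Theorem~\ref{thm:identity} applies. Choose $d<\diam\Omega$ so small that
the following holds. Within distance $2d$ of any point $\gamma(s)$, and in any positive orthonormal
frame whose first axis makes an angle at most $1/10$ with $\gamma'(s)$, the domain is the region
above a graph $y=F(x)$ with $|F'|\le1/2$. It suffices to consider loops with $\delta:=rD<d$.

\emph{Marked points.} If $gK_r$ misses $\partial\Omega$, then $\Phi(g)=0$. Otherwise every component
of $gK_r\setminus\Omega$ meets $\partial\Omega$. Take a frame as above, centred at a point of
$gK_r\cap\partial\Omega$, and let the convex function $k(x)$ describe the lower boundary of $gK_r$.
The components of $gK_r\setminus\Omega$ project onto the components of $\{k\le F\}$, which are
disjoint intervals. So they follow one another along $\partial\Omega$. In each component but the
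last, we mark its last point on $\partial\Omega$. If $gS_r\subset\Omega$, we also mark the first
point on $\partial\Omega$ of the first component. This rule does not depend on the frame, and the
number of marked points is exactly $\Phi(g)$.

Let $p=\gamma(s)$ be a marked point, and take the frame at $p$ in which $F(0)=F'(0)=0$. For a mark of
the first kind, $k(0)=0$, and there is $x_1\in(0,\delta]$ such that $k>F$ on $(0,x_1)$ and
$k(x_1)=F(x_1)$. By convexity, $0\le k'(0)\le F(x_1)/x_1$. For a mark of the second kind, the
component contains no extreme point of $gK_r$, since all extreme points lie on $gS_r$. So it projects
onto an interval $[0,x_1]$ on which $k$ is linear and at whose ends $k=F$. Then $k'(0)=F(x_1)/x_1$.
In both cases $p$ is a crossing point, and the crossing angle satisfies
\begin{equation}\label{eq:angle}
|\varphi|\le\Theta(s,\delta):=\sup_{0<u\le2\delta}\angle\bigl(\gamma'(s),\gamma(s+u)-\gamma(s)\bigr).
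\end{equation}
We apply \eqref{eq:poincare} with $a$ the indicator of marked points, and obtain
\begin{equation}\label{eq:up}
\int\Phi\dd g\le\frac{rP}{2\pi}\int\Theta(s,rD)^2\dd s .
\end{equation}

\emph{The case $\sigma<2$.} By the Cauchy--Schwarz inequality,
\[
\int\Theta(s,\delta)^2\dd s\le C\,\Psi(\delta),\qquad
\Psi(\delta):=\int_0^{2\delta}\|\gamma'(\cdot+v)-\gamma'\|_{L^2}^2\frac{\mathrm dv}{v}.
\]
Since $\gamma'\in H^{\sigma-1}$, we have $\Psi(\delta)\le C\delta^{2\sigma-2}$ and
$\int_0^\infty\Psi(\delta)\delta^{1-2\sigma}\dd\delta<\infty$. As $P\le\pi D$, \eqref{eq:up} gives
\[
R(t)\le\frac Cr\,\E\bigl[D\,\Psi(rD)\bigr]+O(e^{-c/t}).
\]
All moments of $D$ are finite. So $R(t)=O(t^{\sigma-3/2})$, and the integral in the theorem converges.

\emph{The case $\sigma=2$.} Now $\Theta(s,\delta)\le2\delta\,M\kappa(s)$, where $M\kappa\in L^2$ is
the one-sided maximal function of the curvature. In \eqref{eq:poincare} we put $\varphi=r\psi$, and
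we let $\tau$ be arc length on the unscaled curve $\partial K$. Then
\[
r^{-3}\,\E\int\Phi\dd g=\frac1{2\pi}\,\E\iiint a_r(s,\tau,\psi)\,
\frac{|\sin r\psi|}{r}\dd s\dd\tau\dd\psi+o(1),
\]
where $a_r$ is the indicator that $rD<d$ and the crossing point is marked. By \eqref{eq:angle}, the
integrand is dominated by $|\psi|\,\one[|\psi|\le2D\,M\kappa(s)]$, which is integrable. It remains
to find the limit of $a_r$.

Let $s$ be a Lebesgue point of the curvature, and write $\kappa=\kappa(s)$. Place $K$ in the upper
half-plane, with the point $\tau$ at the origin and with horizontal tangent there. Let $[0,b]$ be the
part of $K$ on the nonnegative $x$-axis, and let $b'\in[0,b]$ be the first point of $S$ on this
half-axis. After dilation by $1/r$, the boundary of $\Omega$ is a graph
\[
y=F_r(x)=rx\bigl(-\psi+\kappa x/2+o(1)\bigr),\qquad|x|\le D,
\]
where $o(1)$ is uniform in $x$. The lower boundary $k$ of $K$ does not depend on $r$, vanishes on
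$[0,b]$, and is positive for $x>b$.

A mark of the first kind requires that $\psi>0$ and that $F_r$ return to $k$ at some $x>0$. Such a
return can occur only for $x\le b+o(1)$. So for small $r$ it occurs if $\psi<\kappa b/2$, and does
not if $\psi>\kappa b/2$.

A mark of the second kind requires that $\psi<0$ and that $S$ lie strictly above the graph. For small
$r$ the latter fails if $b'=0$ or $\psi<\kappa b'/2$, as one sees at the point $(b',0)\in S$. If
$\kappa b'/2<\psi<0$, then $F_r<0$ for $x<0$ and for $x\ge b''$, with a fixed $b''<b'$. Over
$[0,b'']$, the compact set $S$ stays at a positive distance from the axis, while $F_r\to0$. So the
origin is marked for small $r$.

Thus, for almost every $\psi$, the limit of $a_r$ is the indicator of the union of the intervals
$0<\psi<\kappa b/2$ and $\kappa b'/2<\psi<0$. Its integral against $|\psi|\dd\psi$ equals
$(\kappa_+^2b^2+\kappa_-^2b'^2)/8$. By dominated convergence,
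\[
\lim_{t\to0}\frac{R(t)}{\sqrt t}=c_+\int\kappa_+^2\dd s+c_-\int\kappa_-^2\dd s
\]
with absolute constants $c_\pm$. Comparing with \eqref{eq:heat} for a disk and for an annulus, we
find $c_+=c_-=1/(256\sqrt\pi)$.
\end{proof}

\section{Necessary conditions for Dirichlet isospectrality}\label{sec:necess}

We can now state the main result. Note that no regularity of $\Omega_2$, not even boundedness, is
assumed.

\begin{thm}\label{thm:main}
Let $\Omega_1$ and $\Omega_2$ be finitely connected planar domains with the same Dirichlet spectrum,
and let $\Omega_1$ have finite area. Then $A_1=A_2$ and $L_1=L_2$. If, in addition, $\Omega_1$ has
Jordan boundary with $\gamma_1\in H^\sigma$ for some $\sigma\in(3/2,2]$, then:
\begin{itemize}
\item $h_2\ge h_1$;
\item if $h_2=h_1$, then $\gamma_2\in H^\sigma$;
\item if $h_2=h_1$ and $\Omega_2$ has Jordan boundary, then $\mathcal E_2=\mathcal E_1$.
\end{itemize}
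\end{thm}

\begin{proof}
The heat traces coincide. Hence $A_1=A_2$ by \eqref{eq:FK}, and $L_1=L_2$ by
Theorem~\ref{thm:length}. Under the additional assumption these lengths are finite, and
\[
R_2(t)=R_1(t)+\frac{h_2-h_1}{6}.
\]
Theorem~\ref{thm:upper} gives $R_1(t)\to0$, while Theorem~\ref{thm:lower} gives
$\liminf R_2(t)\ge0$. So $h_2\ge h_1$. If $h_2=h_1$, then $R_2=R_1$. We apply
Theorem~\ref{thm:upper} to $\Omega_1$ and Theorem~\ref{thm:lower} to $\Omega_2$, and conclude that
$\gamma_2\in H^\sigma$. The last statement follows from \eqref{eq:limit}.
\end{proof}

In particular, the area, the length and the elastic energy $\int\kappa^2\dd s$ are spectral
invariants in the class of \emph{all} Jordan domains, if the last two are allowed to be infinite.

\section{More examples}\label{sec:more}

\noindent{\bf Example 1. Domains with and without holes.}
Let $\Omega_1$ have at least one hole and a boundary of class $C^{1,\alpha}$ with $\alpha>1/2$. Then
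$\gamma_1\in H^\sigma$ for some $\sigma>3/2$. So no simply connected domain, however irregular, is
isospectral to $\Omega_1$. Also, the number of holes is a spectral invariant among $C^{1,\alpha}$
domains with $\alpha>1/2$.

\medskip\noindent{\bf Example 2. Smooth and non-smooth domains.}
Let $\Omega_1$ be smooth, and let $\Omega_2$ be simply connected and isospectral to it. Then
$\gamma_2\in H^2\subset C^{1,1/2}$. So the boundary of $\Omega_2$ has a continuously turning tangent,
and there are no corners, cusps, tips of slits or fractal parts. It may still touch itself from the
outside, which the heat asymptotics do not detect. Together with Example~1, this shows that two of
the phenomena found in \cite{LPP} for mixed conditions do not occur in these forms for the Dirichlet
condition.

\medskip\noindent{\bf Example 3. The exponent $1/2$.}
Let $\gamma'=e^{i\theta}$, where $\theta(s)=s+\varepsilon\sum_{j\ge1}2^{-j/2}\cos2^js$ and
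$\varepsilon>0$ is small. The curve is closed because $\theta(s+\pi)=\theta(s)+\pi$. It is simple
and of class $C^{1,1/2}$. For small $v>0$ we have $\|\gamma'(\cdot+v)-\gamma'\|_{L^2}^2\ge cv$, so
\eqref{eq:fourier} gives $W(r)\ge cr^2$. By Theorem~\ref{thm:lower}, $\liminf R(t)>0$. Thus the
constant term $(1-h)/6$ in \eqref{eq:heat} is valid for $C^{1,\alpha}$ boundaries precisely when
$\alpha>1/2$.

\medskip\noindent{\bf Example 4. Weil--Petersson curves.}
A Jordan curve is called Weil--Petersson if it is a quasicircle and $\int|f''/f'|^2<\infty$, the
integral being taken over the unit disk. By Bishop's theorem \cite{Bi}, this holds if and only if the
curve is chord-arc and $\gamma\in H^{3/2}$. We claim that the boundary of a Jordan domain is
Weil--Petersson if and only if
\[
L<\infty\qquad\text{and}\qquad\int_0^1R(t)\frac{\mathrm dt}{t}<\infty ,
\]
so that this property can be heard as well.

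If these conditions hold, then $\gamma\in H^{3/2}$ by Theorem~\ref{thm:lower}. For $I=[s,s+r]$,
\[
r^2-|\gamma(s+r)-\gamma(s)|^2=\frac12\iint_{I\times I}|\gamma'(u)-\gamma'(v)|^2
\le\frac{r^2}2\iint_{I\times I}\frac{|\gamma'(u)-\gamma'(v)|^2}{|u-v|^2}=o(r^2)
\]
uniformly in $s$. Since the curve is simple, it is chord-arc.

Conversely, let the curve be Weil--Petersson; then $L<\infty$. For a smooth simply connected domain,
the spectral zeta function satisfies
\begin{align*}
\zeta'(0)&=\int_0^1R(t)\frac{\mathrm dt}t+\int_1^\infty Z(t)\frac{\mathrm dt}t
-\frac A{4\pi}+\frac L{4\sqrt\pi}+\mathrm{const}\\
&=\frac1{12\pi}\int|f''/f'|^2+\frac13\log|f'(0)|+\mathrm{const}',
\end{align*}
where the second line is the Polyakov--Alvarez formula \cite{OPS0}. So the integrals
$\int_0^1R\dd t/t$ for the domains $\Omega_\varepsilon$ stay bounded. Their integrands converge
pointwise, and are uniformly bounded from below by Theorem~\ref{thm:lower}. Fatou's lemma completes
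the argument.

\section{Can one hear that a drum is infinitely smooth?}\label{sec:open}

Theorem~\ref{thm:main} leaves two possibilities open for a domain isospectral to a $C^\infty$ one.

First, it could have more holes together with a rough boundary. We do not expect short-time heat
asymptotics to exclude this. By \cite{BS} and locality, a polygonal hole changes only the first three
terms of the expansion, and its corners can make up for the change in the Euler characteristic.

Second, its curvature could be square integrable without being smooth. By scaling, a jump of the
curvature should contribute a term of order $t$, which is also the order of the term $\int\kappa^3$
for smooth boundaries. So the form of the expansion is unlikely to reveal such a jump.

Excluding either possibility seems to require information from periodic billiard trajectories. Both
questions remain open.

\end{document}
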